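# Triviality of the Critical $\Phi^4_4$ Dynamics at Fixed Small Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We treat the $\Phi^4$ equation with mollified space-time white noise in four space dimensions, the critical endpoint of the subcritical regime. For every sufficiently small *fixed* coupling constant we find a counterterm for which the equation has a unique entire solution. This solution converges under diffusive rescaling to a non-degenerate linear stochastic heat equation. We also prove that the effective coupling decays like the inverse logarithm of the scale, with the predicted constant, and derive the logarithmic correction to the critical equation of state. The proof is a non-perturbative renormalisation group for the equation itself and uses no invariant measure.

**MSC 2020:** 60H17, 82C27, 82C28.

## 1. Introduction

This article concerns the equation
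$$\mathcal Lu=-\lambda u^3+hu+\xi+f\qquad\text{on }\mathbb R^{1+4}.\tag{1.1}$$
Here $\mathcal L=\partial_0-\Delta$, $\lambda>0$, $\xi$ is white noise mollified at unit scale, and $f$ is a deterministic forcing. For $f=0$, the field $\rho^{-1}u(\rho^{-2}x_0,\rho^{-1}\bar x)$ solves the same equation with the same $\lambda$, with counterterm $\rho^{-2}h$ and noise mollified at scale $\rho$. Removing the regularisation is thus the same problem as finding the large-scale behaviour of (1.1).

Broux, Otto and Steele [BOS] solve the space-time periodic $\Phi^4$ equation at small coupling when the solution has regularity $\alpha>-1$. Like [Hai, CMW], their theory takes finitely many terms of an expansion as input, and the number of terms diverges as $\alpha\downarrow-1$. Equation (1.1) is the endpoint $\alpha=-1$, where no finite expansion suffices.

For the equilibrium $\Phi^4_4$ measure, Gaussian limits and logarithmic corrections at small coupling are proved in [GK, FMRS, HT, BBS], and Gaussianity at all couplings in [AD]. These works do not describe the time evolution, for which the prediction goes back to [HHM]. They also do not apply to (1.1), whose mollified noise leaves no explicit invariant measure.

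Published results on critical singular SPDEs mostly let the coupling vanish logarithmically with the cutoff, and use a Cole–Hopf transform [CSZ] or a Gaussian invariant measure [CET]. The fixed-coupling theorem [CMT] also rests on a Gaussian invariant measure. The closest works known to us with divergent counterterms are [GR, DS], on the linear four-dimensional Anderson model with vanishing coupling. Piernot and Ying [PY] single out the counterterm as the obstacle for $\Phi^4$ even in dimensions $d\ge5$.

**Theorem.** *For each sufficiently small $\lambda>0$ there is a counterterm $h$ such that (1.1) with $f=0$ has a unique entire solution. Its diffusive scaling limit is a linear stochastic heat equation with finite, non-zero coefficients. The effective coupling at scale $R$ is asymptotic to $16\pi^2/(9\log R)$.*

In the spirit of [BOS], we parameterise all solutions by slowly varying fields, but we do so without a power series. Several ingredients are borrowed:

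- Following a random effective force through the scales comes from [Ku, Du].
- The feedback term in our step resembles nudging in data assimilation [AOT].
- Large fields are controlled by cubic damping, as in [MW, CMW, CG].
- The gradual healing of rare defects is inspired by [BK, SZ].
- The counterterm is found by the argument of Bleher and Sinai [BS].
- Section 6 uses a mass-regulated averaged equation in the manner of [We].

What we add is an exact change of variables with two properties. It has the deterministic cubic equation as a fixed point, and it produces a *bounded* effective force. Large fields then affect only Lipschitz constants, and these can be controlled by an elementary expansion.

### Article Structure

Section 2 states the results. Section 3 defines the renormalisation step and reduces the proof to two propositions. The first is proved in Sections 4 and 5, and the second in Section 6. Section 7 deduces the theorems.

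## 2. Assumptions and Main Results

### 2.1. Setting

Write $x=(x_0,\bar x)$. Let $W$ be white noise on $\mathbb R^{1+4}$ and $\xi=\varrho*W$, where $\varrho\in C_c^\infty$ is radial in $\bar x$ and has integral one.

An *entire solution* is a classical solution on $\mathbb R^{1+4}$, with no growth condition. By the comparison principle and Lemma 2 below, there are a maximal and a minimal entire solution. They are measurable functions of $W$, and are stationary if $f$ is constant. We set
$$u^R(x)=R\,u(R^2x_0,R\bar x),\qquad\beta=\frac9{16\pi^2}.$$
Fields are tested against functions in $C_c^\infty$.

### 2.2. Main Results

**Theorem 1 (Gaussian limit).** *There is $\lambda_0>0$ such that for each $\lambda\in(0,\lambda_0]$ there are $h_c\in\mathbb R$ and $\mathsf a,\mathsf b,\mathsf n>0$ with the following properties. For $h=h_c$ and $f=0$, equation (1.1) almost surely has exactly one entire solution $u$. As $R\to\infty$, the finite-dimensional distributions of $u^R$ converge to those of the centred stationary solution of*
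$$\mathsf a\,\partial_0\Phi-\mathsf b\,\Delta\Phi=\sqrt{\mathsf n}\,W .$$
*The constants $\mathsf a,\mathsf b,\mathsf n$ tend to one as $\lambda\downarrow0$.*

**Theorem 2 (Logarithmic correction).** *Let $\lambda,h_c,\mathsf a,\mathsf b,\mathsf n$ be as above, and let $\hat f$ be smooth and bounded with bounded derivatives. Let $u$ be any random entire solution with forcing $f(x)=R^{-3}(\log R)^{1/2}\hat f(R^{-2}x_0,R^{-1}\bar x)$. Then $(\log R)^{-1/2}u^R$, tested against any test function, converges in $L^1(\Omega)$ to the unique entire solution of*
$$\mathsf a\,\partial_0v-\mathsf b\,\Delta v+\frac{\mathsf a\mathsf b^2}{\beta\,\mathsf n}\,v^3=\hat f .$$
*In particular, for constant $f\downarrow0$, stationary solutions satisfy*
$$\mathbb Eu(0)\sim\Big(\frac{3\,\mathsf n}{16\pi^2\mathsf a\mathsf b^2}\,f\log\frac1f\Big)^{1/3}.$$

Thus the dynamical exponent equals two, with no logarithmic correction to the time scale. We make no claim about large $\lambda$ or about uniqueness of $h_c$.

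## 3. Proof Strategy

### 3.1. Notation

*Boxes* are the unit cubes of $\mathbb Z^{1+4}$, and the *layer* of a box is its time coordinate. We write $|x|$ for the maximum norm and $|x|_{\rm p}=|x_0|^{1/2}+|\bar x|$. For a finite set $S$ of boxes, $\tau(S)+1$ is the least cardinality of a connected set containing $S$.

Let $[g]_x$ be the parabolic Hölder norm of order $41/2$ on the box $x$, let $[g]$ be the global norm, and put $\mathcal B=\{[\varphi]\le B\}$. The norm $\|\cdot\|_p$ is that of $L^p(\Omega)$. A variable attached to $x$ has *range* $n$ if it depends only on the noise within distance $n$ of $x$. For stationary fields, set
$$\langle A,A'\rangle=\int\operatorname{Cov}(A(0),A'(x))\,dx .$$
Let $G_{\mathfrak M}$ be the kernel of $(\mathcal L+\mathfrak M)^{-1}$. Fix a smooth $\chi\ge0$ of integral one, radial in $\bar x$ and supported in $\{10<x_0<11,\ |\bar x|<1\}$.

The constants are chosen in this order:

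1. $C_0,\gamma,B$ in Section 4.
2. The exponents $K$ and $M$ in Sections 5 and 6.
3. A small $\kappa$, then $\epsilon=\kappa/200$ and $N=\lceil12/\epsilon\rceil$.
4. The rates $c_*$ and $c=\epsilon c_*/4$.
5. A large $C_*$, then a large $q$, and finally $\lambda_0$.

A letter $C$ *in an exponent* denotes a number independent of $M$ and of all later choices. Implicit constants are independent of $\lambda$ and of the level $k$. Put
$$\Lambda_0=\lambda^{-1},\quad L_k=\Lambda_k^\kappa,\quad\Lambda_{k+1}=\Lambda_k+\beta\log L_k,\quad r_k=L_0\cdots L_{k-1}.$$
Then $\Lambda_k=\lambda^{-1}+\beta\log r_k$ and $L_k\le L_{k+1}\le2L_k$. We drop the index $k$, use primes for level $k+1$, and set $n_*=(\log L)^2$.

The noise strength $\sigma$ defined below will satisfy $\sigma^2\asymp1/\Lambda$. So $\sigma$ is smaller than every power of $L$ that occurs, $\sigma^{-2\epsilon}\le L^{1/100}$, and $e^{-cn_*}$ is smaller than every power of $\sigma$.

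### 3.2. The Renormalisation Step

An *effective equation* consists of a number $\mu$ and a random map $\mathbf E=(E,O)$ from $2\mathcal B$ to pairs of smooth functions. Its law is invariant under translations, spatial isometries and $\mathbf E(\varphi)\mapsto-\mathbf E(-\varphi)$. The equation is $\mathcal T(\varphi)=f$, where
$$\mathcal T(\varphi)=\mathcal L\varphi+\mu\varphi+\varphi^3-E(\varphi),$$
and $\varphi+O(\varphi)$ represents the field $u$. We set $\zeta=E(0)$ and $\sigma^2=\langle\zeta,\zeta\rangle$.

At level zero, $\varphi=\sqrt\lambda u$, $\mu=-h$, $E=\sqrt\lambda\xi$ and $O=0$. There the input $\varphi$ is unrestricted.

Taylor expansion in $\varphi$ at $0$, followed by Taylor expansion of $\varphi$ at $x$, gives
$$\mathbf E(\varphi)=\sum_{\mathsf m}\mathbf e_{\mathsf m}\,\mathsf m(\varphi)+\mathbf r(\varphi).\tag{3.1}$$
Here $\mathsf m$ runs over the monomials of dimension at most three, where a factor $\partial^{\mathbf n}\varphi$ counts one plus the parabolic degree of $\mathbf n$. The $\mathbf e_{\mathsf m}$ are stationary random fields.

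Let $P(\varphi)$ be the expectation of the $E$-component of the sum. By symmetry it is a combination of $\varphi,\partial_0\varphi,\Delta\varphi,\varphi^3$. Let $o$ be the expected coefficient of $\varphi$ in the $O$-component.

We pass from *old* to *new units* by dividing lengths by $L$ and times by $L^2$. This multiplies $\varphi$ and $O$ by $L$, $\mu$ by $L^2$, and $E$ by $L^3$. Given $\varphi'\in3\mathcal B$ in new units, let $\psi$ solve
$$\mathcal L\psi+\mu\psi+(\varphi'+\psi)^3-\varphi'^3+\gamma\chi*\tanh(\chi*\psi)=F:=E(\varphi'+\psi)-P(\varphi').\tag{3.2}$$
With $\varphi=\varphi'+\psi$ and $\omega=\psi+O(\varphi)-o\varphi'$, define
$$E'(\varphi')=\gamma\chi*\tanh(\chi*\psi),\qquad O'(\varphi')=(1+o)^{-1}\chi*\omega .$$
Then we have the exact identities
$$\mathcal T(\varphi)=\mathcal L\varphi'+\mu\varphi'+\varphi'^3-P(\varphi')-E'(\varphi'),\tag{3.3}$$
$$\varphi+O(\varphi)=(1+o)\big(\varphi'+O'(\varphi')\big)+\omega-\chi*\omega .\tag{3.4}$$

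The coefficients of $P$, and $o$, will be $O(L^C\sigma^2)$. Rescaling time, the field and the equation by factors $1+O(L^C\sigma^2)$ therefore brings the right side of (3.3) to the form $\mathcal T'(\varphi')$. This defines the next level. These factors are irrelevant in all inequalities before Section 6, and we suppress them there.

At level $k$, we denote by $\mathsf t_k,\mathsf z_k,\mathsf y_k$ the accumulated factors that convert time, $\varphi+O$ and $\mathcal T$ to the units of $x_0$, $u$ and $f$ in (1.1). The factor for lengths is $r_k$.

### 3.3. The Inductive Estimates

Rare regions may amplify perturbations by an arbitrarily large factor. We record them by an *activity* $a\ge0$ on boxes. With $a^S=\prod_{y\in S}a(y)$, put
$$\mathcal E_{c,j}f(x)=\sum_{z:\,z_0+j<x_0}\ \sum_{S\subset\{y:\,z_0+j<y_0<x_0\}}a^S\,e^{-c\,\tau(S\cup\{x,z\})}f(z).$$
Write $\mathcal E^*=\mathcal E_{c_*,3}$ and $\mathcal E=\mathcal E_{c,0}$. For a function $g$, $\mathcal Eg$ means $\mathcal E$ applied to $z\mapsto[g]_z$. The restriction on layers ensures that compositions use each box at most once.

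In the following hypotheses, suprema run over $\varphi\in2\mathcal B$.

**(H0)** For $k\ge1$, $|E|\le1$ and $[E]$ is bounded by a constant depending only on $\chi$. The map $\mathbf E$ is continuous for locally uniform convergence.

**(H1)** There is $s(x)\ge\sup[\mathbf E(\varphi)]_x$ of range $n_*$ with $\|s\|_2\le L\sigma$ and $\|s\|_q\le L^5\sigma$. The odd part $\mathbf E^{\rm odd}(\varphi)=\frac12(\mathbf E(\varphi)-\mathbf E(-\varphi))$ satisfies $\|\sup[\mathbf E^{\rm odd}]_x\|_2\le L^K\sigma^2$.

**(H2)** The activity has range $n_*$ and values in $\{0\}\cup[L^{-1/2},\infty)$. Where $a=0$ we have $s\le L^{-50}$, and where $a<L$ we have $\sup[E]_x\le L^{-1}$. For all finite $S$,
$$\mathbb E\prod_{y\in S}(1+C_*a(y))^q\le(1+L^{-10})^{|S|}.$$

**(H3)** For $1\le n\le N$, $\ [D^n\mathbf E(\varphi)[g_1,\dots,g_n]]_x\le L^{n/100}\prod_i\mathcal E^*g_i(x)$.

**(H4)** For $n\ge n_*$ there is $\Delta_n(x)\le2s(x)$ of range $n$ with $\|\Delta_n\|_2\le e^{-cn}$, such that the following holds. If two copies of the noise agree within distance $n$ of $x$, the corresponding maps almost surely satisfy $\sup[\mathbf E-\tilde{\mathbf E}]_x\le\Delta_n(x)$.

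By Gaussian tail bounds, level zero satisfies these hypotheses with $\sigma^2=\lambda$, $s=\sqrt\lambda[\xi]_x$ and $a=L\mathbf 1_{s>L^{-50}}$.

**Proposition 1 (One step).** *Assume (H0)–(H4), $\frac12\le\Lambda\sigma^2\le2$ and $|\mu|\le L^{2K}\sigma^2$. Then the step is almost surely well defined, $\sigma'=\sigma(1+O(L^C\sigma))$, and the next level satisfies (H0)–(H4).*

Errors of relative size $L^C\sigma^2$ are too large to be summed over the levels. In Section 6 we attach to each level *dressed* coefficients
$$\hat a,\ \hat b,\ \hat g,\ \hat\nu/\sigma^2=1+O(L^C\sigma^2),\qquad|\hat\mu-\mu|\le L^{K+5}\sigma^2,$$
for which these errors telescope. In the units of (1.1) they become
$$\mathsf a_k=\frac{\mathsf y_k\mathsf t_k}{\mathsf z_k}\hat a,\qquad\mathsf b_k=\frac{\mathsf y_kr_k^2}{\mathsf z_k}\hat b,\qquad\mathsf g_k=\frac{\mathsf y_k}{\mathsf z_k^3}\hat g,\qquad\mathsf n_k=\mathsf y_k^2\mathsf t_kr_k^4\,\hat\nu .$$

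**Proposition 2 (Flow).** *Assume in addition that $|\hat\mu|\le\Lambda^{-1}L^{-M}$. Then the ratios $\mathsf a_{k+1}/\mathsf a_k$, $\mathsf b_{k+1}/\mathsf b_k$ and $\mathsf n_{k+1}/\mathsf n_k$ are $1+O(\sigma^2/L)$, and*
$$\mathsf g_{k+1}/\mathsf g_k=1-\beta\sigma^2\log L+O(\sigma^2/L),\qquad\hat\mu'=L^2\hat\mu+O(\sigma^2L^{-M-1}).$$

## 4. Pathwise Estimates for One Step

### 4.1. Two Maximum Principle Estimates

**Lemma 1.** *Let $\mathfrak s_0\in(0,1]$ and let $\gamma$ be small in terms of $\mathfrak s_0$. Suppose that $V\ge-\gamma^2$, that $\mathfrak s_0\le\mathfrak s\le1$, that all functions grow at most polynomially, and that*
$$(\mathcal L+V)w+\gamma\chi*(\mathfrak s\,\chi*w)=F,\qquad|F|\le J+(1+V)f .$$
*Then, for some $c_0>0$ and $\mathsf G(x)=\mathbf 1_{x_0>0}|x|_{\rm p}^{-4}e^{-c_0|x|}$,*
$$|w(x)|\lesssim\mathsf G*J(x)+\sup_{y_0\le x_0}e^{-c_0|x-y|}f(y).$$

*Proof.* First let $f=0$. Put $\mathfrak M=\gamma\mathfrak s_0/2$ and $U=V+\gamma\chi*\mathfrak s-\mathfrak M\ge0$. Then $(\mathcal L+\mathfrak M+U)w=F+\gamma e$, where
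$$|e(x)|\le\int(\chi*\chi)(z)\,|w(x-z)-w(x)|\,dz .$$
Let $A=G_{\mathfrak M}*(J+\gamma|e|)$. Kato's inequality gives $|w|+G_{\mathfrak M}*(U|w|)\le A$.

Since $w=G_{\mathfrak M}*(F+\gamma e-Uw)$, we have $|e|\le\Gamma*(J+\gamma|e|+U|w|)$, where
$$\Gamma=\int(\chi*\chi)(z)\,|G_{\mathfrak M}(\cdot-z)-G_{\mathfrak M}|\,dz .$$
Hence $A\le G_{\mathfrak M}*J+2\gamma\Gamma*A$. For small $c_0$ we have $\int\Gamma e^{2c_0|x|}\le C\mathfrak M^{-1/2}$ with $C$ absolute. So the Neumann series converges for small $\gamma$ and gives the bound.

In general, split $F=F_1+F_2$ with $|F_1|\le(1+V)f$ and $|F_2|\le J$, and solve $(\mathcal L+\mathfrak M+U)w_1=F_1$. Comparison with a slowly growing exponential bounds $w_1$ by the second term. Now apply the first case to $w-w_1$. ∎

**Lemma 2 (Keller–Osserman; cf. [MW]).** *If $w\ge0$ and $\mathcal Lw+\frac18w^3\le J$ on $(-\rho^2,0]\times(-\rho,\rho)^4$, then $w(0)\lesssim\rho^{-1}+\sup J^{1/3}$. For fixed $\rho$, the integral of $w^3$ over a compact subset of the interior is $\lesssim1+\int J$.*

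*Proof.* For the first bound, compare with a multiple of $\sup J^{1/3}+(\rho^2+x_0)^{-1/2}+\sum_{i,\pm}(\rho\pm x_i)^{-1}$. For the second, test with the sixth power of a cutoff function and use Young's inequality. ∎

Solutions of (3.2) satisfy $\mathcal L|\psi|+\frac18|\psi|^3\le|F|+4$. Therefore, with an absolute $C_0$,
$$|\chi*\psi|(x)\le C_0\Big(1+\int_{|y-x|\le15}|F|\Big).\tag{4.1}$$
We fix $\mathfrak s_0=\tanh'(2C_0)$, and then $\gamma$ by Lemma 1.

### 4.2. Interpolation

Ordering $S$ along a walk around a spanning tree shows that, for any rate $b>0$,
$$\sum_S\delta^{|S|}e^{-b\,\tau(S\cup\{x\})}\le2\qquad\text{if }\delta\text{ is small in terms of }b.\tag{4.2}$$
Using this with $\delta=1/C_*$, we get
$$\mathcal Ef(x)\lesssim\Theta(x)\sup_ze^{-c|x-z|/4}f(z),\qquad\Theta(x)=\sup_{\Gamma\ni x}e^{-c|\Gamma|/4}\prod_{y\in\Gamma}(1+C_*a(y)),\tag{4.3}$$
where $\Gamma$ is connected. There are exponentially many such $\Gamma$ of a given size, so (H2) gives $\|\Theta\|_q\lesssim1$ for large $q$.

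**Lemma 3.** *Let $\mathbf F$ be $\mathbf E$, one of its components, or its odd part, and suppose that $\sup[\mathbf F]_x\le\mathfrak m$. Then for $\varphi\in\mathcal B$ and $1\le n\le6$,*
$$[D^n\mathbf F(\varphi)[g_1,\dots,g_n]]_x\le L^{n/50}(\mathfrak m\wedge1)^{1-\epsilon}\prod_i\mathcal Eg_i(x).$$
*The same holds for the difference of two copies of $\mathbf E$, with the sum of their activities.*

*Proof.* We may assume $\mathfrak m\le1$. By a partition of unity, we may also assume that $g_i$ has norm at most one and is supported next to a box $z_i$. The margin of three layers in $\mathcal E^*$ accommodates this.

Put $K_i=L^{1/100}\mathcal E^*g_i(x)$ and consider $\mathbf F(\varphi+\sum t_ig_i)$ for $|t_i|\lesssim\min(1,1/K_i)$. The Landau–Kolmogorov inequality between the orders $0$ and $N$ bounds the mixed derivative by $C\mathfrak m^{1-n/N}\prod\max(1,K_i)$. By (H3) it is also at most $C\prod K_i$.

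Take the geometric mean, with weight $\epsilon/2$ on the second bound. It remains to note that $\max(K_i,K_i^{\epsilon/2})$ is at most $CL^{1/100}$ times the kernel of $\mathcal E$ at $(x,z_i)$. ∎

With (H2), this gives on $\mathcal B$
$$[DE\,g]_x\le(L^{-20}+a(x))\,\mathcal Eg(x),\qquad[D^n\mathbf E[g_1,\dots,g_n]]_x\le L^{3/5}(L^{-20}+a(x))\prod_i\mathcal Eg_i(x)\quad(n\le3).\tag{4.4}$$
Lemma 3 and (H1) also show that $o$ and the coefficients of $P$ are at most $L^{K+1}\sigma^2$ in old units.

Finally, Lemma 3 and (H4) show that $\mathbf E(\phi)$ and its first six derivatives at a deterministic $\phi$ are *quasi-local*. By this we mean that, for $n\ge n_*$, they are approximated by variables of range $n$ with an error exponentially small in $n$.

### 4.3. Existence and Size of $\psi$

For $k\ge1$, (3.3) reads in old units
$$\mathcal L\varphi+\mu\varphi+\varphi^3=E(\varphi)+O(L^{-3}).$$
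By (H0), Lemma 2 and Schauder estimates, we can fix $B$ so that all solutions lie in $\mathcal B$, even with an additional forcing of norm one.

A solution exists by the Schauder–Tychonoff theorem. Indeed, add $\varphi$ to both sides and invert $\mathcal L+1+(\cdot)^3$. For large $B$, the resulting map preserves $\mathcal B\cap\{|\varphi|\le2\}$, which is compact for locally uniform convergence. For $k=0$, existence follows by exhaustion from Lemma 2.

We denote new boxes by $Q$ and assign each old box to the new box containing its centre. Put $s^E=s\wedge1$ if $k\ge1$ and $s^E=s$ if $k=0$, so that $|E|\le s^E$. Call $Q$

- *bad* if $s(y)>L^{-60}$ for some $y\in Q$;
- *massive* if $\sum_{y\in Q}s^E(y)\ge L$.

By (4.1), $|\chi*\psi|\le2C_0$ at distance more than $20$ from the massive boxes. There all tangent and secant slopes of $\tanh$ that occur are at least $\mathfrak s_0$.

Write (3.2) as a linear equation with $\mathfrak s=\tanh(\chi*\psi)/\chi*\psi$, and replace $\mathfrak s$ by $\mathfrak s\vee\mathfrak s_0$. By (4.1), the resulting additional source is bounded by $C\int_{|y-x|\le30}|F|$. Lemma 1 yields
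$$|\psi|\lesssim\mathsf G*\Big(|F|+\int_{|y-\cdot|\le30}|F|\Big).\tag{4.5}$$

Such estimates can be localised by multiplying the unknown by a cutoff function. The commutators are supported near the transition region. By Lemma 2 and the interior gradient estimate, they are $\lesssim L^3(1+\max s^E)$ there.

Cutting off at distance $n_*/4$ from $Q$ gives, uniformly in $\varphi'$,
$$[\mathbf E']_Q\lesssim L^{-3}\sum_{|Q'-Q|\le n_*/3}e^{-c_0|Q-Q'|}\sum_{y\in Q'}s(y)+L^C\sigma^2+e^{-c_0n_*/5}L^3(1+\max s).\tag{4.6}$$
The maximum runs over the same old boxes as the sum. For the component $E'$ one may replace $s$ by $s^E$.

### 4.4. Chains of Defects

In every new box within distance $50$ of a massive one, *mark* one old box. Put
$$\tilde a=a+L^{-20}+L^{10}\mathbf 1_{\rm marked},\qquad\vartheta=10^{-5},\qquad\theta=10^{-3}.$$
For old boxes, let $d(x,y)$ be the distance of the corresponding new boxes. For a set $S$ of old boxes, let $\#S$ be the number of new boxes it meets, and let $\tau'(S)$ be $\tau$ of that set of new boxes. Let $x^-$ be the old box directly below $x$ in time. Define
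$$\mathcal Zf(x)=\sum_S(C\tilde a)^SL^{-\vartheta\#S}\sup_ze^{-c_1\tau'(S\cup\{x,z\})}f(z),$$
where $z_0\le x_0$ and $S\subset\{y:z_0<y_0\le x_0\}$.

The constants $C$ and $c_1$ may deteriorate a number of times bounded in terms of $N$. The rate $c_1$ depends only on $c_0$ and $N$, and we take $c_*$ to be half its final value. With this convention,
$$\mathcal Z\mathcal Zf\le\mathcal Zf,\qquad\mathcal Z(f_1f_2)\le\mathcal Zf_1\,\mathcal Zf_2,\qquad\sum_{y_0\le x_0}e^{-c_0d(x,y)}\tilde a(y)f(y^-)\lesssim L^\vartheta\mathcal Zf(x).\tag{4.7}$$
The first inequality holds because a set $S$ splits into an earlier and a later part in at most $|S|+1$ ways. For the second, give $S$ to the first factor and halve the rate. The third is the contribution of singletons.

**Lemma 4.** *Let $\mathsf k(x,y)=\min(1+|x-y|_{\rm p},L)^{-1}e^{-c_0d(x,y)}$. For marked $y$, let $\mathcal Mf(y)$ be $L^{-8}$ times the sum of $f(z)$ over $z_0<y_0$ and $d(y,z)\le50$. Otherwise let $\mathcal Mf(y)=0$. If $f\ge0$ has polynomial growth and*
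$$f(x)\le f_0(x)+C\sum_{y_0\le x_0}\mathsf k(x,y)\,\tilde a(y)\,(\mathcal Ef+\mathcal Mf)(y),\tag{4.8}$$
*then almost surely $f(x)\le L^{\theta/2}\mathcal Zf_0(x)$ and $\mathcal Ef(x)\le L^{\theta/2}\mathcal Zf_0(x^-)$.*

*Proof.* Iterate (4.8). A term consists of boxes $y_i$, sets $S_i$ and input boxes $z_i$. In the order of layers,
$$y_1>S_1>z_1\ge y_2>S_2>\cdots .$$
So the $y_i$ and the elements of the $S_i$ are distinct. Their union $S$ arises in at most $2^{|S|}$ ways.

Sum over the intermediate $z_i$ using half of the exponential decay in $\mathcal E$, or the factor $L^{-8}$ in $\mathcal M$. This produces $C\mathsf k(y_i,y_{i+1})$. The other half of the decay is at most $C^{|S_i|}$ times the product of $\mathsf k$ over a spanning tree of $S_i\cup\{y_i\}$. Each term is therefore bounded by
$$(C\tilde a)^S\sup_z\Big(\prod_e\mathsf k(e)\Big)e^{-c_0d(y_{\rm last},z)}f_0(z),$$
where $e$ runs over a tree spanning $S\cup\{x\}$. The exponential factors combine to at most $e^{-c_0\tau'(S\cup\{x,z\})}$.

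Suppose $\#S>32$. By a parity argument, $S$ meets at least $\max(2,\#S/32)$ pairwise non-adjacent new boxes. A closed walk around the tree splits into that many segments, each joining points at parabolic distance at least $L/2$. On each segment, the product of $\min(1+|e|_{\rm p},L)$ is at least $L/2$. Each edge is used twice, so the polynomial factors multiply to at most $L^{-\#S/100}$.

In all cases they are thus at most $L^{\vartheta(32-\#S)}$, which proves the first bound. The second follows by prefixing one more block to each term.

The remainder of the iteration tends to zero, because $\mathcal Z$ is almost surely finite on functions of polynomial growth. This follows from (4.3), (4.10) and Step 1 of Section 5, none of which uses the present lemma. ∎

### 4.5. Proof of (H3) at the Next Level

**Step 1. Derivatives of $\psi$.** Let $w_n=D^n\psi[g_1,\dots,g_n]$. Let $f_n(x)$ be the norm of $D^n\varphi[g_1,\dots,g_n]$ on the old box $x$, with derivatives measured in old units and amplitude in new units. For $k=0$, the supremum norm suffices.

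With $V=\mu+3\varphi^2$ and $\mathfrak s=\tanh'(\chi*\psi)$,
$$(\mathcal L+V)w_n+\gamma\chi*(\mathfrak s\,\chi*w_n)=DE(\varphi)[D^n\varphi]+J_n .$$
Replace $\mathfrak s$ by $\mathfrak s\vee\mathfrak s_0$ and apply Lemma 1, followed by the interior Schauder estimate on old boxes.

In old units, $\mathsf G$ integrated over a box is $\lesssim\mathsf k$. So by (4.4), the term with $DE$ gives the $\mathcal E$-term in (4.8). The change of $\mathfrak s$ gives a source within distance $40$ of the massive boxes. It involves $w_n$ only at least $19$ new layers earlier, so it is covered by the $\mathcal M$-term, using the marked box five layers below the source.

Thus $f_n$ satisfies (4.8), and it remains to bound $f_0$. For $n=1$ we have $|J_1|\lesssim(1+V)[g_1]$. For $n\ge2$, $J_n$ consists of three kinds of terms.

- Terms from the cube, from $P$ and from $\tanh$ are bounded by $C(1+V)$ times products of lower derivatives. These are evaluated at the same point or at bounded new distance in the past.
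- Terms with $D^jE$, $j\ge4$, carry the factor $L^{3-j}L^{j/100}\le1$.
- Terms with $D^jE$, $j=2,3$, contribute at most $CL^{1-j}L^{3/5}\sum_y\mathsf k(x,y)\tilde a(y)\prod_i\mathcal Ef_{n_i}(y)$, by (4.4).

The first two kinds are treated by the $f$-term in Lemma 1, and the third by the last inequality in (4.7). Lemma 4 and induction on $n$ give
$$f_n(x)\le L^{\theta(2n-1)}\prod_i\mathcal Z[g_i](x),\qquad\mathcal Ef_n(x)\le L^{\theta(2n-1)}\prod_i\mathcal Z[g_i](x^-).\tag{4.9}$$

The difference of two solutions of (3.2) satisfies the same inequality, with secant coefficients. This proves uniqueness and Lipschitz dependence on $\varphi'$. Differentiability then follows by taking difference quotients. Uniqueness also gives the symmetries and, with compactness, the continuity in (H0).

**Step 2. Derivatives of $\mathbf E'$.** The bound (4.9) passes to $E'$, evaluated at least ten layers later. In $O'$, the terms with $D^jO$, $j\ge2$, carry the factor $L^{1-j+j/100}\le1$. The term with $DO$ is an average over old boxes, bounded by $CL^{-6}\sum_yL^{3/5}\tilde a(y)\mathcal Ef_n(y)$. So (4.7) applies to it as well.

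**Step 3. The new activity.** Let $\tilde Z_Q=\prod_{y\in Q}(1+C\tilde a(y))$, with the final constant $C$ of $\mathcal Z$. We require $C_*\ge2C$. With $Q^-$ the box five layers below $Q$, define
$$a'(Q)=L^{-\vartheta}\tilde Z_{Q^-}\mathbf 1\{\tilde Z_{Q^-}>L^{\vartheta/2}\}+L^2\,\mathbf 1_{\rm m}(Q)+L^{-1/2}\,\mathbf 1_{\rm b}(Q).$$
Here $\mathbf 1_{\rm m}$ and $\mathbf 1_{\rm b}$ indicate a massive, respectively bad, box within distance $n_*/2$.

Group the sets $S$ in $\mathcal Z$ according to the new boxes they meet. Each such box $Q^-$ contributes at most
$$L^{-\vartheta}(\tilde Z_{Q^-}-1)\le L^{-\vartheta/2}+a'(Q).$$
Sum out the terms $L^{-\vartheta/2}$ by (4.2), using half of the rate. For $x$ at least nine new layers below $Q$, and at bounded distance from it, this gives
$$\mathcal Z[g](x)\lesssim\mathcal E'^*g(Q).\tag{4.10}$$
Since $2\theta<1/100$, (H3) follows. The improved exponent also absorbs the implicit constants.

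## 5. Stochastic Estimates for One Step

We complete the proof of Proposition 1. For random fields, $O(\cdot)$ refers to the local norm in $L^{q/100}(\Omega)$, unless another norm is specified.

**Step 1. The activity.** The range and the values of $a'$ are as required in (H2). Put
$$Z_Q=\prod_{y\in Q}(1+Ca(y)),\qquad\hat Z_Q=\prod_{y\in Q}(1+C_*a(y)).$$
If $k\ge1$ and $Q$ is massive, at least $L/2$ of its old boxes have $a\ge L^{-1/2}$. Hence $Z_Q\le e^{-\sqrt L/4}\hat Z_Q$. For $k=0$ we enforce this inequality by multiplying $\hat Z_Q$ by $e^{\sqrt L}$ on massive boxes, which have probability at most $e^{-L}$.

In both cases $\mathbb E\prod_{Q\in T}\hat Z_Q^q\le2^{|T|}$ for finite $T$. This follows from (H2), or from Gaussian tails when $k=0$.

Let $S^+$ be the $n_*$-neighbourhood of a finite set $S$ of new boxes. We claim that
$$\prod_{Q\in S}(1+C_*a'(Q))^q\le\prod_{Q\in S^+}\big(1+L^{-20}\hat Z_Q^q\big)\,e^{\mathbf 1\{Q\text{ bad}\}}.$$
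There are three contributions to check.

- Away from marks, the first term of $a'$ is non-zero only if $2Z>L^{\vartheta/2}$. It then contributes at most $(CL^{-\vartheta/2}Z)^q\le L^{-20}\hat Z^q$, for large $q$.
- A massive box causes an additional factor $\exp(O(\log^{11}L))$ through its marks and its neighbourhood. This is absorbed by $e^{-q\sqrt L/4}$.
- A bad box causes a factor $\exp(O(n_*^5L^{-1/2}))\le e$.

Both $\hat Z_Q$ and the event that $Q$ is bad have range $2$. By (H1), this event has probability at most $L^{-20}$.

Expand the product into a sum over $T\subset S^+$, and bound the indicators within distance $5$ of $T$ by one. The remaining indicators are independent of $(\hat Z_Q)_{Q\in T}$. The expectation is therefore at most $\exp(CL^{-20}|S^+|)$, which proves the moment bound in (H2).

**Step 2. The majorant.** Let $s'(Q)$ be the conditional essential supremum of $\sup[\mathbf E']_Q$, given the noise within distance $n_*'$. It is bounded by the right side of (4.6).

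If $\mathbf 1_{\rm b}(Q)=0$, this gives $s'\le L'^{-50}$. If $\mathbf 1_{\rm m}(Q)=0$, it gives $\sup[E']_Q\lesssim L^{-2}$. This completes (H2).

Split the old boxes into $O(n_*^5)$ independent classes and use Rosenthal's inequality for non-negative variables. This yields
$$\|s'\|_q\lesssim L^3\|s\|_1+n_*^5L^{-3+6/q}\|s\|_q+L^C\sigma^2\lesssim L^4\sigma .$$

**Step 3. Locality.** Let $\tilde W$ agree with $W$ within new distance $n\ge n_*'$ of $Q$. The difference $\tilde\psi-\psi$ solves the secant equation of Section 4.5, with the additional source $\tilde E(\tilde\varphi)-E(\tilde\varphi)$. Within distance $n/2$ of $Q$, the two noises have the same massive boxes, and this source is bounded by $L^3\Delta_j$ with $j\gtrsim Ln$.

Localise at distance $n/4$, as in Section 4.3. Beyond that distance the difference is bounded by $CL$ when $k\ge1$. When $k=0$, only its values near the transition region enter. So (4.8) holds, with $f_0$ generated by the source just described and by terms of size $L^3(1+\max s^E)$ at distance at least $n/4$.

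The resulting bound on $\mathbf E'-\tilde{\mathbf E}'$ depends on $W$ alone. By Lemma 4, (4.3) and Hölder's inequality, its $L^2$ norm is at most $L^Ce^{-c_1n/20}\le\frac12e^{-cn}$. Twice its conditional expectation, capped at $2s'$, is an admissible $\Delta_n'$. This proves (H4). The same argument shows that $\psi$ is quasi-local.

**Step 4. Linearisation.** By (4.5) and Schauder estimates, $\psi=O(L^C\sigma)$ uniformly in $\varphi'$. Let
$$\mathsf G_{\varphi'}=(\mathcal L+\mu+3\varphi'^2+\gamma\chi*\chi*)^{-1},$$
which exists by Lemma 1 and the method of continuity. Lemma 3 bounds $\mathbf E(\varphi'+\psi)-\mathbf E(\varphi')$ by $O(L^C\sigma^2)$. Hence, uniformly in $\varphi'$,
$$\begin{aligned}\psi&=\mathsf G_{\varphi'}\big(E(\varphi')-P(\varphi')\big)+O(L^C\sigma^2),\\E'&=\gamma\chi*\chi*\psi+O(L^C\sigma^2),\\O'&=\chi*\big(\psi+O(\varphi')-o\varphi'\big)+O(L^C\sigma^2).\end{aligned}\tag{5.1}$$
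This exponent $C$ does not depend on $K$, since $P$ and $\mu$ enter only through the bound $\sigma$. We take $K=C+5$.

In particular, $\zeta'=\mathsf P\zeta+O(L^C\sigma^2)$, where $\mathsf P=\gamma\chi*\chi*\mathsf G_0$ has integral $1+O(L^C\sigma^2)$. By quasi-locality, $\sigma'=\sigma(1+O(L^C\sigma))$.

**Step 5. Contraction.** Insert (3.1) into (5.1). In old units, each derivative $\partial^{\mathbf n}\varphi'$ is of size $L^{-1}$ to the power of its dimension. Lemma 3 and (4.3) give
$$\|\mathbf e_{\mathsf m}\|_2+L^4\big\|\sup_{\varphi'}|\mathbf r(\varphi')|\big\|_2\le L^{1/5}\mathfrak A .$$
Here $\mathfrak A=L\sigma$ for $\mathbf E$, and $\mathfrak A=L^K\sigma^2$ for its odd part. In new units the remainder thus contributes $O(L^{-4/5}\mathfrak A)$ in $L^2$.

The expectations of the $\mathbf e_{\mathsf m}$ are cancelled by $P$ and $o$. The exceptions are the terms of $O$ of dimension at least two, and these gain a factor $L^{-1}$.

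The centred coefficients are integrated against test functions that decay exponentially and are bounded in $C^4$, uniformly in $\varphi'$. It therefore suffices to estimate their local $H^{-4}$ norms in new units.

By quasi-locality, the spectral density $S$ of a centred coefficient $e$ satisfies
$$S\lesssim n_*^5\|e\|_2^2+\sigma^{10},\qquad|\nabla S|\lesssim n_*^6\|e\|_2^2+\sigma^{10}.$$
After the change of coordinates, the density is $L^{-6}S(L^{-2}p_0,L^{-1}\bar p)$. So averaging gains a factor $L^{-3}n_*^3$.

A term of dimension at least one in $E$, and any term in $O$, carries a factor at most $L^2$. It therefore contributes $O(L^{-1/2}\mathfrak A)$.

The remaining term is $L^3\zeta$. Here $S(0)=\sigma^2$, and the bound on $\nabla S$ shows that it contributes $O(\sigma+n_*^3L^{1/2}\sigma)$. Since $\mathsf G_{\varphi'}$ is even in $\varphi'$, this term is absent from the odd part. Altogether,
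$$\big\|\sup[\mathbf E']_Q\big\|_2\lesssim L^{2/3}\sigma,\qquad\big\|\sup[\mathbf E'^{\rm odd}]_Q\big\|_2\lesssim L^{K-1/2}\sigma^2 .$$
As $s'\le\sup[\mathbf E']_Q+\Delta'_{n_*'}$, this proves (H1), and hence Proposition 1. ∎

## 6. The Flow of the Couplings

We evaluate (3.3) and (3.4) on trial fields, and compute both sides to one-loop order. Put $m=L^{-M}$. An extra factor $\sigma^{1/2}$ outweighs every power of $m$ that occurs.

By quasi-locality, joint cumulants of $\mathbf E(\phi)$ and its derivatives obey their Hölder bound times $C\exp(-\mathrm{diam}/L)$. A tilde denotes centring.

**Step 1. Trial fields.** In old units we use two kinds of deterministic background.

1. The constant $\phi=m$, with $\mathfrak M=m^2+3\phi^2$.
2. The wave $\phi=m^{10}\cos(p\cdot x)$, where $p\in\{0,(m^2,0),(0,me_1)\}$, with $\mathfrak M=m^2$.

In Step 3 we also use $\phi=0$, with $\mathfrak M=m^2$. Let
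$$\varphi'=\phi+G_{\mathfrak M}*\tilde E'(\phi),\qquad\varphi=\varphi'+\psi(\varphi').$$
To keep $\varphi'$ in $\mathcal B$, we clip $\tanh(\chi*\psi)$ at height $m^3$ in this definition. By (H1), this changes it by $O(\sigma^{10})$.

Write $\varphi=\bar\varphi+X$ with $\bar\varphi=\mathbb E\varphi$. By (5.1), $\bar\varphi=\phi+O(m^{-5}\sigma^2)$ and
$$X=G_{\mathfrak M}*\eta+O(m^{-C}\sigma^2),\qquad\eta=\tilde E(\phi)+m^2\mathsf K\tilde E(\phi),\tag{6.1}$$
with $\mathsf K=\mathsf G_\phi$. In the second case there is a further error $O(m^{15}\sigma)$, which is harmless below. To see (6.1), add the linearised equations for $\psi$ and $\varphi'-\phi$, in which the feedback terms cancel.

At level $k+1$, $\varphi'$ has the same form, with $\mathsf K=0$ and with $m$ replaced by $Lm$. The next two steps therefore apply to both levels.

Let $\mathsf K_0$ be the convolution kernel $\mathsf K$ at $\phi=0$. Put
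$$H=G_{m^2}*(\delta+m^2\mathsf K_0),\qquad X_0=H*\zeta,$$
$$\mu_m=\mu-\mathbb E\,DE(0)[1]+3\,\mathbb EX_0^2-\mathbb E\,D^2E(0)[1,X_0].$$
We define $\hat\mu$ by the same formula, with the heat kernel $G_0$ in place of $H$.

**Step 2. The mean.** Taylor expansion gives
$$\mathbb E\mathcal T(\varphi)=\mathcal L\bar\varphi+\bar\varphi^3+\mu\phi+3\phi\,\mathbb EX^2-\mathbb EE(\phi)-\mathbb E\,DE(\phi)[X]+O(\sigma^{5/2}).\tag{6.2}$$

Consider first the constant background. Then $\mathbb EX^2$ is the integral of the covariance of $\eta$ against
$$\frac12\int_{|x_0|}^\infty e^{-\mathfrak Mt}(4\pi t)^{-2}e^{-|\bar x|_2^2/4t}\,dt=\mathcal C_0(x)-\frac{\mathfrak M}{32\pi^2}\log\frac1{\mathfrak M}+\mathfrak M\,\mathcal C_1(x)+O\big(\mathfrak M^{3/2}(1+|x|)\big).$$
Here $\mathcal C_0$ is homogeneous of degree $-2$, and $\mathcal C_1$ has logarithmic singularity and growth. The covariance of $\eta$ equals that of $\zeta$, plus terms proportional to $\phi^2$ and to $m^2$, plus $O(L^C\sigma^2m^4)$.

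Similarly,
$$\mathbb E\,DE(\phi)[X]=\int\mathbb E\,DE(\phi)[\eta(\cdot-z)]\,G_0(z)\,e^{-\mathfrak Mz_0}\,dz+O(\sigma^{5/2}).$$
The expectation under the integral is odd in $\phi$ and decays exponentially in $z$ on the scale $L^C$. We expand it to third order in $\phi$, and expand the exponential to first order.

For the wave, we may replace $X$ by $X_0$ and $DE(\phi)$ by $D^2E(0)[\phi,\cdot]$. The term $DE(0)[X]$ is negligible, by the bound on the odd part. We then expand $\phi$ around the base point to second order.

In both cases, we obtain
$$\begin{aligned}\mathbb E\mathcal T(\varphi)={}&\mathcal L\bar\varphi+\bar\varphi^3+\mu_m\phi+A_0\partial_0\phi-A_1\Delta\phi\\&+\big(A_2-\beta\sigma^2\ell_m\big)\phi^3+O(L^C\sigma^2m^3\sup|\phi|),\end{aligned}\tag{6.3}$$
where $\ell_m=\log\frac1m-\frac23\log4$. The logarithm comes from the identity, valid for $\phi=m$,
$$\frac{3\phi}{32\pi^2}\Big(\mathfrak M\log\frac1{\mathfrak M}-m^2\log\frac1{m^2}\Big)=\beta\,\ell_m\,\phi^3 .$$
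The same expansions give
$$\mathbb EO(\varphi)=A_3\phi+O(L^C\sigma^2m\sup|\phi|),\qquad\mu_m=\hat\mu+O(L^C\sigma^2m^2).$$

The numbers $A_i=O(L^C\sigma^2)$ depend only on the effective equation, and not on $m$ or $\mathsf K$. We define
$$\hat a=1+A_0-A_3,\qquad\hat b=1+A_1-A_3,\qquad\hat g=1+A_2-3A_3 .$$
In terms of $w=\mathbb E(\varphi+O(\varphi))$, (6.3) becomes
$$\mathbb E\mathcal T(\varphi)=\hat a\,\partial_0w-\hat b\,\Delta w+\mu_mw+(\hat g-\beta\sigma^2\ell_m)w^3+O(L^C\sigma^2m^3\sup|\phi|).\tag{6.4}$$
For the wave, (6.4) is understood on the Fourier mode $p$.

**Step 3. The noise.** Let $\phi=0$, so that $\varphi=X$ is stationary and centred. Then $\mathcal T(X)=\mathcal LX-\zeta-\mathcal N$, where
$$\mathcal N=DE(0)[X_0]+\tfrac12D^2E(0)[X_0,X_0]-\mu X_0-X_0^3+O(\sigma^{7/2})\quad\text{in }L^2 .$$
The bound on the odd part gives $\|\mathcal N\|_2\le\sigma^{5/2}$. All these fields are quasi-local on a scale $m^{-C}$, and derivatives do not contribute to $\langle\cdot,\cdot\rangle$. Hence
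$$\langle\mathcal T,\mathcal T\rangle=\sigma^2+2\langle\mathcal N,\zeta\rangle+O(\sigma^4m).$$

Expand $\langle\mathcal N,\zeta\rangle$ in cumulants. The terms in which $\zeta$ is paired with a single factor $X_0$ sum to $-\sigma^2\mu_m\int H$. The other terms have the forms
$$\kappa(DE,X_0,\zeta),\quad\kappa(D^2E,\zeta)\,\mathbb E[X_0X_0],\quad\kappa(D^2E,X_0,X_0,\zeta),\quad\kappa(X_0,X_0,X_0,\zeta),$$
where $\kappa$ denotes a joint cumulant.

Each is an integral of kernels $H$ against rapidly decaying cumulants of total size $L^C\sigma^4$. After integration over unit boxes,
$$|H|\lesssim L^C(1+|x|_{\rm p})^{-4},\qquad|H-G_0|\lesssim L^Cm\,(1+|x|_{\rm p})^{-3}.$$
Every position that can move far from the base point is attached to it by at least two such kernels. The parabolic dimension is six, so replacing $H$ by $G_0$ gives convergent integrals and costs $O(L^C\sigma^4m)$.

Let $\hat\nu$ be $\sigma^2$ plus twice the sum of these limiting terms. Then
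$$\langle\mathcal T,\mathcal T\rangle=\hat\nu-2\sigma^2\mu_m\int H+O(L^C\sigma^4m).\tag{6.5}$$
At level $k$, we have $\int H=m^{-2}+O(L^C)$, and $\mu_m=O(L^C\sigma^2m)$ by the hypothesis of Proposition 2. So $\int H$ may be replaced by $m^{-2}$. At level $k+1$, $\int H$ is exactly the inverse of the regulating mass.

**Step 4. Comparison of the levels.** We now use the units of (1.1), keeping all normalising factors. By (3.3), the two fields $\mathcal T$ coincide.

By (3.4), the two functions $w$ coincide for a constant background. For the wave, their $p$-modes agree up to relative error $O(L^C\sigma^2m^2)$. Indeed, $\chi*\mathbb E\omega=(1+o)\mathbb EO'$ has amplitude $O(L^C\sigma^2\sup|\phi|)$, and $\hat\chi(p)=1+O(L^2m^2)$.

Compare (6.4) at the two levels.

- The wave with $p=0$ shows that the two values of $\mu_m$ agree up to $O(L^C\sigma^2m^3)$ in old units. Hence $\hat\mu'=L^2\hat\mu+O(L^C\sigma^2m^2)$.
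- The other two waves then show that $\mathsf a_k$ and $\mathsf b_k$ change by factors $1+O(L^C\sigma^2m)$.
- The constant background, together with $\ell_m-\ell_{Lm}=\log L$, gives $\mathsf g_{k+1}/\mathsf g_k=1-\beta\sigma^2\log L+O(L^C\sigma^2m)$.

In (6.5), the terms containing $\mu_m$ agree up to $O(L^C\sigma^4m)$. So $\mathsf n_k$ changes by a factor $1+O(L^C\sigma^2m)$.

Choosing $M$ larger than all the exponents $C+1$, here and in Section 7, proves Proposition 2. ∎

## 7. Proof of the Main Results

**Step 1. The counterterm.** Put $\hat\sigma_k^2=\mathsf g_k\mathsf n_k/(\mathsf a_k\mathsf b_k^2)$, so that $\hat\sigma_k^2=\sigma_k^2(1+O(L_k^C\sigma_k^2))$. Consider the condition
$$|\hat\mu_k|\le\Lambda_k^{-1}L_k^{-M}.\tag{7.1}$$
As long as (7.1) holds, $|\mu_k|\le L_k^{2K}\sigma_k^2$, and Propositions 1 and 2 give
$$\hat\sigma_{k+1}^{-2}=\hat\sigma_k^{-2}+\beta\log L_k+O(1/L_k).$$
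Since $\Lambda_k\ge\Lambda_0+\beta k$, the accumulated error is a small fraction of $\Lambda_k$, and is $o(\Lambda_k)$ as $k\to\infty$. So the hypothesis on $\Lambda\sigma^2$ propagates.

The function $h\mapsto\hat\mu_k$ is continuous wherever it is defined. Indeed, compactness and uniqueness for (3.2) show inductively that $\mathbf E_k$ is almost surely continuous along any convergent sequence of parameters. Lemma 3 and dominated convergence transfer this to derivatives and expectations.

Now $\hat\mu_0$ equals $-h$ plus a constant. Suppose that (7.1) holds up to level $k$ on a closed interval, and that $\hat\mu_k$ takes the two extreme values at the endpoints. By Proposition 2, $\hat\mu_{k+1}$ overshoots both extreme values of the next level. So a subinterval has the same property at level $k+1$. Let $h_c$ lie in all these nested intervals.

For $h=h_c$, the series $\sum\sigma_k^2/L_k$ converges and is $O(\lambda^\kappa)$. Hence
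$$(\mathsf a_k,\mathsf b_k,\mathsf n_k)\to(\mathsf a,\mathsf b,\mathsf n)=(1,1,1)+O(\lambda^\kappa),\qquad\mathsf g_k\log r_k\to\frac{\mathsf a\mathsf b^2}{\beta\,\mathsf n}.\tag{7.2}$$
The undressed coefficients have the same limits. Also $\mathsf z_k\asymp(r_k\sigma_k)^{-1}$ and $\mathsf y_k\asymp r_k^{-3}\sigma_k^{-1}$.

**Step 2. Decomposition of a solution.** Let $u$ be an entire solution and $\varphi_0=\sqrt\lambda u$. Given $\varphi_j$, solve
$$\mathcal L\varphi'+\mu\varphi'+\varphi'^3-P(\varphi')=\gamma\chi*\tanh\big(\chi*(\varphi_j-\varphi')\big)+f$$
for $\varphi'$, as in Section 4.3. This is possible, with $\varphi'\in\mathcal B$ after normalisation, as long as the forcing has norm at most one at that level.

Then $\psi_j=\varphi_j-\varphi'$ solves (3.2). By uniqueness, $\varphi_{j+1}=\varphi'$ solves the next effective equation. Our estimates are uniform over the inputs, so the measurability of this choice plays no role.

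Given $R$, choose $k$ with $\ell=R/r_k\in[L^M,L^{M+2}]$. By (3.4),
$$u-\mathsf z_k\big(\varphi_k+O_k(\varphi_k)\big)=\sum_{j<k}\mathsf z_j(\omega_j-\chi*\omega_j),\qquad\|\omega_j\|_2\le L_j^C\sigma_j .$$
Against a test function at scale $R$, the $j$-th term gains a factor $(r_{j+1}/R)^2$. The sum therefore contributes $O(L^C/\ell)\to0$ to $u^R$.

**Step 3. Proof of Theorem 2.** The forcing has norm $O(\ell^{-3})$ at level $k$, and is smaller at earlier levels. By (H1), the term $O_k$ contributes $O(L^C\ell\sigma)\to0$ to $(\log R)^{-1/2}u^R$.

By (7.2), the field $v_R=(\log R)^{-1/2}(\mathsf z_k\varphi_k)^R$ solves the limit equation up to two errors. The coefficients are perturbed by $o(1)$, and there is an additional source $F_R$. This source has a majorant whose expectation tends to zero uniformly.

Let $v_R^*$ be the entire solution with the same coefficients and without $F_R$. Entire solutions of such equations are unique, by Lemma 2 applied to their difference. By compactness, $v_R^*\to v$ locally uniformly.

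On a cylinder of radius $\rho$, subtract from $|v_R-v_R^*|$ the heat potential of $|F_R|$ restricted to that cylinder. The positive part of the result is a subsolution of the homogeneous cubic equation. By Lemma 2 it is $O(1/\rho)$ near the centre. Letting $R\to\infty$ and then $\rho\to\infty$ proves the convergence.

The formula for $\mathbb Eu(0)$ is the case $\hat f=1$, in which $\log R\sim\frac13\log(1/f)$. ∎

**Step 4. Proof of Theorem 1.** For $f=0$ the decomposition continues for ever. Since $\varphi_j=\psi_j+\varphi_{j+1}$, and each level divides amplitudes by $L$, summing over $O(1/\kappa)$ levels gives $\varphi_j=O(L_j^C\sigma_j)$ in the units of level $j\ge1$.

By (5.1), it follows that
$$\psi_j=\mathsf G_0\zeta_j+O(L^C\sigma^2),\qquad\zeta_{j+1}=\mathsf P_j\zeta_j+O(L^C\sigma^2).$$
Sum over $k\le j<k+3M$. Since $\mathcal L\mathsf G_0=1-\mathsf P$ up to a negligible mass term, we obtain, in the units of level $k$,
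$$\varphi_k=\mathcal L^{-1}\big(1-\mathsf P_k\cdots\mathsf P_{k+3M-1}\big)\zeta_k+O(L^{C-3M}\sigma).$$
The error is $o(\sigma/\ell)$.

The product of the $\mathsf P_j$ is a bounded Fourier multiplier concentrated at frequencies much smaller than $1/\ell$. The symbol of $\mathcal L^{-1}$ is square integrable near the origin. So this product disappears in the limit.

Moreover, $O_k(\varphi_k)=O_k(0)+O(L^C\sigma^2)$. Averaged at scale $\ell$, this is $O(L^C\sigma\ell^{-3})$ plus a negligible error, and hence also $o(\sigma/\ell)$.

It remains to show that $\ell^3\sigma^{-1}\zeta_k(\ell^2x_0,\ell\bar x)$ converges to white noise. Its spectral density is $1+O(L^C|p|/\ell)$, so it suffices to use compactly supported test functions.

By (H4), we may replace $\zeta_k$ by a field of range $n_*$. Its fourth moment is at most $L^C\sigma^4$, and $\ell\ge L^M$. Splitting space-time into independent blocks separated by thin corridors, Lyapunov's central limit theorem applies. With (7.2), this proves the convergence of $u^R$ for every random entire solution.

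These estimates also show that $u^R$, tested against a test function, is bounded in $L^1(\Omega)$. Applied to the maximal and the minimal solution, which are stationary, this forces both to have mean zero. Since they are ordered, they coincide. ∎
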